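\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{Theo}{Theorem}[section]
\newtheorem{Lemm}[Theo]{Lemma}
\newtheorem{Prop}[Theo]{Proposition}
\newtheorem{Cor}[Theo]{Corollary}

\numberwithin{equation}{section}

\newcommand{\CP}{\mathbb{C}P}
\newcommand{\uC}{\underline{\mathbb{C}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\Arf}{Arf}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\sign}{sign}

\begin{document}
\title{Symplectic non-rigidity of toric manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a symplectic toric manifold is not determined by its diffeomorphism type together with the cohomology class and the deformation class of its symplectic form. Examples exist in every complex dimension at least $6$. In higher dimensions there are examples which are deformation equivalent as projective varieties, and families of examples of any finite size. The manifolds are distinguished by an Arf invariant of their holomorphic spheres of least area.
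\end{abstract}

\maketitle

\section{Introduction}

By a \emph{toric manifold} we mean a smooth projective toric variety over $\C$. A \emph{symplectic toric manifold} is a toric manifold with a K\"ahler form invariant under the compact torus. We call two closed symplectic manifolds $(M,\omega)$ and $(M',\omega')$ \emph{weakly symplectomorphic} if there is a diffeomorphism $\Psi:M\to M'$ such that
\begin{itemize}
\item $\Psi^*[\omega']=[\omega]$, and
\item $\Psi^*\omega'$ is joined to $\omega$ by a path of symplectic forms, along which the cohomology class may vary.
\end{itemize}
Such a diffeomorphism matches the cohomology rings, the symplectic classes, the Chern classes and the Gromov--Witten invariants. We prove that all of this does not determine a symplectic toric manifold.

\begin{Theo}\label{main1}
For every $n\geq 6$ there are two symplectic toric manifolds of complex dimension $n$ which are weakly symplectomorphic but not symplectomorphic.
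\end{Theo}

It does not help to require that the varieties be deformations of one another. Moreover, an arbitrarily small change of the K\"ahler class can make the difference disappear.

\begin{Theo}\label{main2}
There are toric manifolds $M$ and $M'$ with invariant K\"ahler forms $\omega_\lambda$ and $\omega'_\lambda$, whose classes depend affinely on $\lambda>0$, with the following properties.
\begin{enumerate}
\item $M$ and $M'$ are connected by a finite chain of smooth projective families over $\C$, all of whose fibers are toric manifolds.
\item $(M,\omega_\lambda)$ and $(M',\omega'_\lambda)$ are weakly symplectomorphic for every $\lambda>0$, and symplectomorphic for every $\lambda>1$.
\item They are not symplectomorphic for $\lambda=1,\frac12,\frac13,\dots$.
\end{enumerate}
\end{Theo}

\begin{Theo}\label{main3}
For every $k\geq1$ there are $k+1$ symplectic toric manifolds of complex dimension $6k$, any two of which are weakly symplectomorphic and no two of which are symplectomorphic.
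\end{Theo}

The background is the \emph{cohomological rigidity problem} of Masuda and Suh \cite{MS}: does the integral cohomology ring determine a toric manifold up to diffeomorphism? Ishida \cite{I} proved that Bott towers are determined by their filtered cohomology rings, and Choi, Hwang and Jang \cite{CHJ} settled the problem for Bott manifolds. The symplectic version asks whether the cohomology ring and the class $[\omega]$ determine a symplectic toric manifold up to symplectomorphism. Affirmative results were obtained by McDuff \cite{M3} for the cohomology rings of products of projective spaces, and by Pabiniak and Tolman \cite{PT} for Bott manifolds with rational forms and the rational cohomology ring of $(\CP^1)^n$. Recently Fu, Gong, Ivanov and Li \cite{FGIL} found toric manifolds with isomorphic cohomology rings which are not homotopy equivalent. That failure is topological. It leaves open the symplectic part of the problem: are two symplectic toric manifolds symplectomorphic once a diffeomorphism matches their symplectic classes? Theorem \ref{main1} gives a negative answer, even within a deformation class. By contrast, weakly symplectomorphic toric surfaces are symplectomorphic \cite{M2}.

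The key step in \cite{I} is that a sum of two line bundles over a Bott manifold has a nowhere zero section whenever its second Chern class vanishes. It was discovered in \cite{FGIL}, by means of Rokhlin's theorem, that this fails over some toric threefolds $B$. We use the same criterion, on an example convenient for our purposes, to obtain two rank $2$ bundles over $B$ with the same Chern classes and different Arf invariants. We place them in larger bundles over $B\times\CP^1$ which \emph{are} isomorphic. The projectivizations are then diffeomorphic, but the holomorphic spheres of least area still detect the rank $2$ summands.

The idea of distinguishing deformation equivalent forms by the bordism class of the spheres of least area is due to McDuff \cite{M1}, who used it to find cohomologous non-isotopic forms on $S^2\times S^2\times T^2$. Smith and Ward \cite{SW} have extended her construction to non-isotopic forms on simply connected monotone manifolds. Our argument uses spin bordism, and it excludes all symplectomorphisms. It does not decide complex dimensions $3$, $4$ and $5$. Nor does it decide the case of Bott manifolds; by \cite[Proposition 3.4]{I}, a Bott manifold cannot serve as $B$.

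Section \ref{sec2} collects facts on projective bundles and the Arf invariant. The threefold $B$ is constructed in Section \ref{sec3}. In Section \ref{sec4} we define our manifolds and show that they are weakly symplectomorphic. Section \ref{sec5} contains the obstruction to a symplectomorphism, and the three theorems are deduced in Section \ref{sec6}.

Cohomology is integral unless other coefficients are indicated.

\section{Preliminaries}\label{sec2}

We write $\gamma^\alpha$ for the complex line bundle with first Chern class $\alpha$, and $\uC=\gamma^0$. A sum of line bundles is called \emph{decomposable}. An \emph{invariant divisor} of a toric manifold is a prime torus invariant divisor, and its cohomology class is denoted by the same letter.

We use the following standard facts on a toric manifold $X$ (see \cite{CLS}). It is simply connected. Its cohomology is torsion free and generated by $\HH^2(X)$, the relations being the products of invariant divisors with empty intersection. Each $\gamma^\alpha$ has a unique holomorphic structure. The tangent bundle is stably isomorphic to $\bigoplus\gamma^D$, where $D$ runs over the invariant divisors. A class in $\HH^2(X;\R)$ contains an invariant K\"ahler form if and only if it is positive on all invariant curves.

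For $\eta=\bigoplus_{i}\gamma^{\alpha_i}$ of rank at least $2$ over $X$, the bundle $P(\eta)$ of lines in $\eta$ is a toric manifold. We always write $y$ for the first Chern class of the dual of its tautological line bundle. Then
\begin{equation}\label{eq:ring}
\HH^*(P(\eta))=\HH^*(X)[y]\Big/\Big(\prod_i(y+\alpha_i)\Big).
\end{equation}
The invariant divisors of $P(\eta)$ are the pull-backs of those of $X$, together with one divisor of class $y+\alpha_i$ for each $i$. An invariant curve is a line in a fiber or lies in one of the sections $P(\gamma^{\alpha_i})$, on which $y=-\alpha_i$. Hence, for $\xi\in\HH^2(X;\R)$,
\begin{equation}\label{eq:kahler}
y+\xi\text{ is K\"ahler}\iff \xi-\alpha_i\text{ is K\"ahler for every }i.
\end{equation}

Let $D$ and $D'$ be disjoint invariant divisors of $X$ and let $\zeta$ be decomposable. The passage, in either direction, between
\[
\eta_0=\zeta\oplus\gamma^{\alpha}\oplus\gamma^{\alpha+D+D'}
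\quad\text{and}\quad
\eta_1=\zeta\oplus\gamma^{\alpha+D}\oplus\gamma^{\alpha+D'}
\]
is called a \emph{move}. It generalizes the classical deformation of Hirzebruch surfaces.

\begin{Lemm}\label{lem:move}
There is a smooth projective family over $\C$ whose fiber over $0$ is $P(\eta_0)$ and whose other fibers are $P(\eta_1)$. If both manifolds carry K\"ahler forms in the class $y+\xi$, then there is a symplectomorphism between them which preserves $y$ and every class in $\HH^2(X)$.
\end{Lemm}
\begin{proof}
The equations of $D$ and $D'$ have no common zero, so their Koszul complex
\[
0\to\gamma^\alpha\to\gamma^{\alpha+D}\oplus\gamma^{\alpha+D'}\to\gamma^{\alpha+D+D'}\to0
\]
is exact. Multiply its extension class by $t\in\C$ and add $\zeta$. This gives a vector bundle over $X\times\C$, whose projectivization is the required family.

A smooth trivialization of this vector bundle along $\C$ turns the family into a family $J_t$ of complex structures on $P(\eta_0)$, compatibly with $y$ and $\HH^2(X)$. The K\"ahler form of $P(\eta_0)$ tames $J_t$ for small $t\neq0$. So does the K\"ahler form transported from $P(\eta_1)$. The segment between the two consists of cohomologous symplectic forms, and Moser's theorem applies.
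\end{proof}

We turn to the Arf invariant, which is the isomorphism $\Omega_2^{\mathrm{Spin}}\cong\Z/2$. Recall that a stable oriented bundle with $w_2=0$ over a simply connected space has exactly one spin structure. Let $B$ be a closed, oriented, simply connected $6$-manifold, and let $W$ be a complex vector bundle of rank $2$ over $B$ with $c_1(W)\equiv w_2(B) \pmod 2$. The zero set $\Sigma$ of a transverse section of $W$ is a closed surface, and the derivative of the section identifies its stable tangent bundle with the restriction of $TB-W$. The unique spin structure on $TB-W$ thus makes $\Sigma$ a spin surface, and we put
\[
\Arf(W):=\Arf(\Sigma)\in\Z/2 .
\]
A generic homotopy of sections gives a spin bordism, so this does not depend on the section. In particular $\Arf(W)=0$ if $W$ has a nowhere zero section. This is a geometric form of the $\alpha$-invariant of Atiyah and Rees \cite{AR}.

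We compute it by Rokhlin's formula (see \cite{FK} and \cite[Section 6]{KT}), which reads as follows. Let $Y$ be a closed oriented $4$-manifold with a spin structure on $TY\oplus\gamma^c$. Let $\Sigma$ be the zero set of a transverse section of $\gamma^c$. Give it the spin structure determined by $T\Sigma\oplus(\gamma^c\oplus\gamma^c)\cong (TY\oplus\gamma^c)|_\Sigma$, where the spin structure on $\gamma^c\oplus\gamma^c$ is pulled back from $\CP^\infty$. Then
\begin{equation}\label{eq:rokhlin}
\Arf(\Sigma)\equiv\frac{c^2[Y]-\sign Y}{8}\pmod2 .
\end{equation}
The next lemma restates the criterion of \cite[Section 2]{FGIL} in these terms.

\begin{Lemm}\label{lem:arf}
If $u,v\in\HH^2(B)$ satisfy $uv=0$ and $u+v\equiv w_2(B)\pmod 2$, then
\[
\Arf(\gamma^u\oplus\gamma^v)\equiv\frac{(u^3-p_1(B)u)[B]}{24}\pmod 2 .
\]
\end{Lemm}
\begin{proof}
Let $Y$ be the zero set of a transverse section of $\gamma^u$, and let $\Sigma\subset Y$ be the zero set of a transverse section of $\gamma^v|_Y$. The bundle $TY\oplus\gamma^v$ inherits a spin structure from $TB-\gamma^u+\gamma^v$. The resulting spin structure on $\Sigma$ comes from one on $TB-\gamma^u-\gamma^v$ over $B$, so it is the one which defines $\Arf(\gamma^u\oplus\gamma^v)$. Now $v^2[Y]=uv^2[B]=0$, and the signature theorem gives $3\sign Y=(p_1(B)-u^2)u[B]$. The lemma follows from \eqref{eq:rokhlin}.
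\end{proof}

\begin{Lemm}\label{lem:bordism}
Let $N$ be a closed simply connected manifold, and let $\nu_0$, $\nu_1$ be complex vector bundles of rank $2$ over $N$ with the same first Chern class $c$. Let $Z_i$ be the zero set of a transverse section of $\nu_i$, and assume that each $Z_i$ is connected and simply connected. Suppose that there are a compact orientable manifold $\cC$ with boundary $Z_0\sqcup Z_1$ and a smooth map $\ev:\cC\to N$ extending the inclusions, such that
\[
w_2(\cC)\equiv\ev^*(w_2(N)+c)\pmod2 .
\]
Then $\Arf(g^*\nu_0)=\Arf(g^*\nu_1)$ for every smooth map $g:B\to N$ with $g^*c\equiv w_2(B)\pmod 2$.
\end{Lemm}
\begin{proof}
For large $l$, lift $\ev$ to a neat embedding $\cC\subset N\times\R^l\times[0,1]$ with boundary components $Z_i\times\{0\}\times\{i\}$. Its normal bundle $\nu$ restricts to $\nu_i\oplus\R^l$ on $Z_i$. By assumption $\nu\oplus\ev^*\gamma^c$ is orientable and has $w_2=0$. Fix a spin structure on it. Since $Z_i$ is simply connected, its restriction to $Z_i$ is, up to reversal of the orientation, the restriction of the unique spin structure on $\nu_i\oplus\gamma^c$ over $N$.

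After a homotopy, $g$ is transverse to $\ev$, $Z_0$ and $Z_1$. The preimage of $\cC$ in $B\times\R^l\times[0,1]$ is then a compact $3$-manifold with boundary $g^{-1}(Z_0)\sqcup g^{-1}(Z_1)$. Its stable tangent bundle is the difference of the pull-backs of
\[
TB\oplus g^*\gamma^c\quad\text{and}\quad\nu\oplus\ev^*\gamma^c .
\]
Both have spin structures, so the $3$-manifold is spin. The surface $g^{-1}(Z_i)$ is the zero set of a transverse section of $g^*\nu_i$. By the first paragraph, its induced spin structure comes from one on $TB-g^*\nu_i$ over $B$, up to reversal of the orientation. Such a reversal does not change an element of $\Omega_2^{\mathrm{Spin}}\cong\Z/2$, and the lemma follows.
\end{proof}

\section{Rank $2$ decomposable vector bundles over a toric threefold}\label{sec3}

From now on, $B$ is the blow-up of $(\CP^1)^3$ along the two disjoint invariant curves
\[
\CP^1\times\{0\}\times\{0\}\quad\text{and}\quad\{0\}\times\CP^1\times\{\infty\}.
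\]
Let $e_1$, $e_2$ be the exceptional divisors, and let $t_1$, $t_2$, $t_3$ be the pull-backs of the positive generators of the second cohomology groups of the three factors. These five classes form a basis of $\HH^2(B)$. The invariant divisors have the classes
\[
t_1,\quad t_1-e_2,\quad t_2,\quad t_2-e_1,\quad t_3-e_1,\quad t_3-e_2,\quad e_1,\quad e_2 .
\]
The simplicial complex of the fan is obtained from the boundary of the octahedron by subdividing two edges, so it is a flag complex. In other words, invariant divisors which meet pairwise have a common point. The ten disjoint pairs give the relations
\begin{equation}\label{eq:relations}
\begin{gathered}
t_1^2=t_2^2=t_3^2=0,\qquad t_2e_1=t_3e_1=t_1e_2=t_3e_2=e_1e_2=0,\\
e_1^2=-t_2t_3,\qquad e_2^2=-t_1t_3 .
\end{gathered}
\end{equation}
The only nonzero cubic monomials are $t_1t_2t_3$, $t_1e_1^2$ and $t_2e_2^2$. Their values on $[B]$ are $1$, $-1$ and $-1$. Summing the invariant divisors and their squares, we get
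\[
c_1(B)=2(t_1+t_2+t_3)-e_1-e_2,\qquad p_1(B)=-3(t_2t_3+t_1t_3).
\]
We put
\[
u=18t_1+6t_2+t_3-3e_1-3e_2,\qquad v=-36t_1+12t_2+t_3-6e_1+6e_2,
\]
and
\[
W=\gamma^u\oplus\gamma^v,\qquad W'=\uC\oplus\gamma^{u+v}.
\]

\begin{Prop}\label{prop:pair}
We have $uv=0$ and $u+v\equiv w_2(B)\pmod2$. The bundles $W$ and $W'$ have the same total Chern class, but $\Arf(W)=1$ and $\Arf(W')=0$.
\end{Prop}
\begin{proof}
By \eqref{eq:relations},
\[
\begin{split}
uv={}&(216-216)t_1t_2+(18-36+18)t_1t_3+(6+12-18)t_2t_3\\
&+(108-108)t_1e_1+(36-36)t_2e_2=0,
\end{split}
\]
so $c(W)=c(W')$. Modulo $2$ we have $u+v\equiv e_1+e_2\equiv c_1(B)$. Furthermore
\[
u^3[B]=6\cdot18\cdot6-3\cdot18\cdot9-3\cdot6\cdot9=0,\qquad p_1(B)u[B]=-3(18+6)=-72 .
\]
Lemma \ref{lem:arf} gives $\Arf(W)\equiv72/24\equiv1$. Finally, $W'$ has a nowhere zero section.
\end{proof}

Thus $W$ and $W'$ are not isomorphic. After a stabilization, however, they are connected by holomorphic deformations.

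\begin{Lemm}\label{lem:stable}
There is a decomposable bundle $U$ over $B$ such that $W\oplus U$ and $W'\oplus U$ are connected by a finite chain of moves.
\end{Lemm}
\begin{proof}
Write the elements of the group ring $\Z[\HH^2(B)]$ as combinations of the $\gamma^\alpha$. Let $K$ be its quotient by the ideal generated by the elements $(1-\gamma^D)(1-\gamma^{D'})$, where $D$ and $D'$ are disjoint invariant divisors. The Chern character $K\to\HH^*(B;\Q)$ is injective. This is the known presentation of the $K$-ring (cf.\ \cite{SU}), and we include a proof.

Under a homomorphism from $K$ to a field, the invariant divisors $D$ for which $\gamma^D$ is not sent to $1$ meet pairwise. So they contain a common fixed point, and the remaining divisors generate $\HH^2(B)$. Hence every $\gamma^\alpha$ is sent to $1$, and the augmentation ideal of the noetherian ring $K$ is nilpotent. The graded ring associated with the powers of this ideal is a quotient of $\HH^*(B)$, via $\alpha\mapsto\gamma^\alpha-1$. The composite of this quotient map with the graded Chern character is the inclusion $\HH^*(B)\subset\HH^*(B;\Q)$. This proves injectivity.

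It follows that $W=W'$ in $K$. In the group ring we therefore have $W-W'=\sum_s(P_s-Q_s)$, where $P_s$ and $Q_s$ are decomposable bundles of rank $2$ which differ by a move. Put $U=\bigoplus_sQ_s$. Then $W\oplus U$ has the same summands as $W'\oplus\bigoplus_sP_s$, and we replace the $P_s$ by the $Q_s$ one at a time.
\end{proof}

\section{Projective bundles over $B\times\CP^1$}\label{sec4}

Let $X=B\times\CP^1$, and let $x$ be the positive generator of $\HH^2(\CP^1)$. We omit pull-backs from the notation. Let $V$ be a decomposable bundle of rank $j$ over $B$ such that
\begin{equation}\label{eq:V}
\uC\text{ is a summand of }V\quad\text{and}\quad c_1(V)=0 .
\end{equation}
We consider the bundles and toric manifolds
\[
\eta=V\oplus(W\otimes\gamma^{-x}),\quad \eta'=V\oplus(W'\otimes\gamma^{-x}),\qquad
M=P(\eta),\quad M'=P(\eta').
\]
The complex dimension of $M$ and $M'$ is $j+5$.

Fix an ample class $\theta\in\HH^2(B)$. Choose an integer $m$ so large that $(m-2)\theta-\alpha$ is K\"ahler whenever $\gamma^\alpha$ is a summand of $V$ or of a bundle in the chain of Lemma \ref{lem:stable}. This includes the summands of $W$ and $W'$. By \eqref{eq:kahler}, for every $\lambda>0$ there are invariant K\"ahler forms $\omega_\lambda$ on $M$ and $\omega'_\lambda$ on $M'$ in the class
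\[
\lambda x+y+m\theta .
\]
We use two choices of $V$.

\begin{Prop}\label{prop:small}
If $V=\uC$, then $(M,\omega_\lambda)$ and $(M',\omega'_\lambda)$ are weakly symplectomorphic for every $\lambda>0$.
\end{Prop}
\begin{proof}
The rank $3$ bundles $\eta$ and $\eta'$ have the same Chern classes. Since $\HH^*(X)$ is torsion free, they are stably isomorphic. So they are classified by two lifts to $BU(3)$ of one map $X\to BU$. The obstructions to a homotopy between the lifts lie in $\HH^i(X;\pi_i(U/U(3)))$, $i\leq8$. The $10$-skeleton of $U/U(3)$ is the suspension of $\CP^4/\CP^2$. It is a $7$-sphere with a $9$-cell attached by the Hopf map, because $Sq^2$ is nonzero on $\HH^6(\CP^4;\Z/2)$. Hence $\pi_i(U/U(3))=0$ for $i\leq6$ and for $i=8$. As $X$ has no odd cohomology, all obstructions vanish, and $\eta\cong\eta'$ as smooth complex vector bundles.

Let $\Psi:M\to M'$ be the induced diffeomorphism. It covers the identity of $X$, is holomorphic on the fibers and preserves $y$. In particular $\Psi^*[\omega'_\lambda]=[\omega_\lambda]$. The closed forms
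\[
\tau_s=(1-s)\omega_\lambda+s\Psi^*\omega'_\lambda\qquad(0\leq s\leq1)
\]
are K\"ahler on the fibers. Let $\sigma$ be the pull-back of a K\"ahler form on $X$. For all sufficiently large $t$ and all $s$, the form $\tau_s+t\sigma$ is nondegenerate on the $\tau_s$-orthogonal complements of the fibers, hence symplectic. For $s=0$ and $s=1$ it is symplectic for all $t\geq0$, being K\"ahler on $M$ and on $M'$ respectively. These three segments join $\omega_\lambda$ to $\Psi^*\omega'_\lambda$.
\end{proof}

\begin{Prop}\label{prop:large}
Let $V=\uC\oplus U\oplus U\oplus U^*\oplus U^*$, with $U$ as in Lemma \ref{lem:stable}. Then statements \emph{(1)} and \emph{(2)} of Theorem \ref{main2} hold.
\end{Prop}
\begin{proof}
The divisors $B\times\{0\}$ and $B\times\{\infty\}$ give a move between $\gamma^\alpha\oplus\gamma^\alpha$ and $\gamma^{\alpha+x}\oplus\gamma^{\alpha-x}$. Together with Lemma \ref{lem:stable}, this yields chains of moves
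\[
\begin{split}
U\oplus U\oplus(W\otimes\gamma^{-x})
&\sim(U\otimes\gamma^{x})\oplus\big((U\oplus W)\otimes\gamma^{-x}\big)\\
&\sim(U\otimes\gamma^{x})\oplus\big((U\oplus W')\otimes\gamma^{-x}\big)\\
&\sim U\oplus U\oplus(W'\otimes\gamma^{-x}).
\end{split}
\]
So $\eta$ and $\eta'$ are connected by moves, and (1) follows from Lemma \ref{lem:move}.

Every summand that occurs is of the form $\gamma^{\alpha+\varepsilon x}$, where $m\theta-\alpha$ is K\"ahler on $B$ and $\varepsilon\leq1$. If $\lambda>1$, then by \eqref{eq:kahler} the class $\lambda x+y+m\theta$ is K\"ahler on every manifold in the chain. Lemma \ref{lem:move} gives a symplectomorphism $\Psi_\lambda:(M,\omega_\lambda)\to(M',\omega'_\lambda)$ preserving $x$, $y$ and $\theta$. For arbitrary $\lambda>0$, the form $\Psi_2^*\omega'_\lambda$ is cohomologous to $\omega_\lambda$, and both are joined to $\Psi_2^*\omega'_2=\omega_2$ by segments of symplectic forms.
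\end{proof}

\section{Holomorphic spheres of area one}\label{sec5}

Here $V$ is any decomposable bundle satisfying \eqref{eq:V}. Fix a positive integer $r$, and equip $M$ and $M'$ with the forms $r\omega_{1/r}$ and $r\omega'_{1/r}$. Their class $x+r(y+m\theta)$ is integral. On both manifolds, let $A$ be the second homology class on which $x$ takes the value $1$ while $y$ and $\HH^2(B)$ vanish. It has area one.

Let $Z\subset M$ and $Z'\subset M'$ be the submanifolds of lines contained in $V$. Each is the product $P(V)\times\CP^1$, where $P(V)$ is formed over $B$. Projecting the tautological line to the other summand of $\eta$ or $\eta'$ exhibits them as the zero sets of transverse sections of
\[
W\otimes\gamma^{y-x}\quad\text{and}\quad W'\otimes\gamma^{y-x}.
\]
In both cases the Poincar\'e dual class is
\begin{equation}\label{eq:q}
q=y^2+(u+v-2x)y-x(u+v).
\end{equation}
A holomorphic sphere is called \emph{regular} if its linearized Cauchy--Riemann operator is surjective.

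\begin{Lemm}\label{lem:lines}
The following statements hold in $M$, and likewise in $M'$.
\begin{enumerate}
\item The holomorphic spheres in the class $A$ are exactly the spheres $\{z\}\times\CP^1\subset Z$, up to reparametrization. They are regular, and $c_1(A)=0$.
\item Every holomorphic sphere of area one on which $c_1$ vanishes lies in the class $A$.
\end{enumerate}
\end{Lemm}
\begin{proof}
(1) A holomorphic sphere in the class $A$ projects to a point of $B$ and maps isomorphically to $\CP^1$. Since $y(A)=0$, it is given by a line subbundle of degree zero of $\mathcal O^{\oplus j}\oplus\mathcal O(-1)^{\oplus2}$. Such a subbundle is a constant line in $\mathcal O^{\oplus j}$. On this sphere the tangent bundle of $M$ is $\mathcal O(2)\oplus\mathcal O^{\oplus(j+2)}\oplus\mathcal O(-1)^{\oplus2}$. Its degree and its first cohomology vanish, so the sphere is regular \cite[Lemma 3.3.1]{McS}.

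(2) The symplectic class is $x+r\big(y+(m-2)\theta\big)+2r\theta$. The integral classes $x$, $y+(m-2)\theta$ and $\theta$ are nonnegative on holomorphic curves, the second being a limit of K\"ahler classes by \eqref{eq:kahler}. So $\theta$ vanishes on a sphere of area one, and the sphere projects to a point of $B$. The values of $(x,y)$ on it are then $(1,0)$ or $(0,1)$. In the second case it is a line in a fiber, and $c_1=j+2\neq0$.
\end{proof}

We shall need products as well. Let $T$ and $T'$ be symplectic toric manifolds with integral forms, possibly points, and put
\[
N=M\times T,\qquad N'=M'\times T' .
\]
We regard $A$ as a homology class of $N$ and of $N'$. Its holomorphic spheres are again regular, and they sweep out $Z\times T$ and $Z'\times T'$.

Let $J$ be an almost complex structure on $N$ tamed by the symplectic form. Every nonconstant $J$-holomorphic sphere has a positive integer area. Hence the spheres in the class $A$ are simple, and a sequence of them cannot degenerate into several components. By Gromov compactness \cite[Section 5.3]{McS}, they form a compact space modulo $G=PSL_2(\C)$, also when $J$ varies in a compact family. The action of $G$ on them is free and proper. If all of them are regular, the \emph{universal curve}
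\[
\cC(J)=\{J\text{-holomorphic maps }\CP^1\to N\text{ in the class }A\}\times_G\CP^1
\]
is a closed manifold with an evaluation map to $N$. For the complex structure $J_0$ of $N$, the evaluation map is a diffeomorphism of $\cC(J_0)$ onto $Z\times T$.

\begin{Lemm}\label{lem:moduli}
Let $J_1$ be a tame almost complex structure on $N$ whose spheres in the class $A$ are all regular. Then there are a compact orientable manifold $\cC$ with boundary $\cC(J_0)\sqcup\cC(J_1)$ and a smooth map $\ev:\cC\to N$ extending the evaluation maps, such that
\[
w_2(\cC)\equiv\ev^*(w_2(N)+u+v)\pmod2 .
\]
\end{Lemm}
\begin{proof}
Choose a generic path $J_t$ of tame almost complex structures from $J_0$ to $J_1$. The pairs $(t,f)$, where $f$ is a $J_t$-holomorphic sphere in the class $A$, form a transversely cut out manifold with boundary $\widetilde\cM$ \cite[Section 3.1]{McS}. Put
\[
\cM=\widetilde\cM/G,\qquad\cC=\widetilde\cM\times_G\CP^1 .
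\]
These are compact manifolds with boundary. Let $p:\cC\to\cM$ be the projection, $T_p$ its vertical tangent bundle, and $\ev:\cC\to N$ the evaluation map.

Let $p_!:K(\cC)\to K(\cM)$ be the index of the fiberwise $\bar\partial$-operator \cite{AS}. The tangent space of $\widetilde\cM$ is the kernel of a surjective operator, namely the linearized Cauchy--Riemann operator on $f^*TN$ with the variable $t$ added to its source. The linearized operator differs from a complex linear Cauchy--Riemann operator by a term of order zero, which does not affect the index bundle. The complex bundles $(TN,J_t)$ are homotopic to $(TN,J_0)$. The directions along the $G$-orbits form the bundle $p_!T_p$ of fiberwise holomorphic vector fields. So, as stable real bundles,
\begin{equation}\label{eq:tangent}
T\cC=p^*\big(p_!\ev^*TN-p_!T_p\big)+T_p .
\end{equation}
The right hand side is complex, and hence $\cC$ is orientable. We compute its first Chern class modulo $2$.

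The class $h=\ev^*x$ has degree one on the fibers of $p$. Give $\gamma^h$ a fiberwise holomorphic structure. Its spaces of holomorphic sections over the fibers form a rank $2$ bundle $E^*$ over $\cM$. This identifies $\cC$ with $P(E)$ and $\gamma^h$ with the dual of the tautological bundle. Thus $\HH^*(\cC)$ is free over $\HH^*(\cM)$ with basis $1,h$, and
\[
h^2+c_1(E)h+c_2(E)=0 .
\]
But $h^2=\ev^*x^2=0$. Therefore $c_1(E)=0$. It follows that $T_p\cong\gamma^{2h}$ and that $p_!T_p=\operatorname{Sym}^2E^*$ has zero first Chern class. So the last two terms of \eqref{eq:tangent} contribute nothing modulo $2$.

The bundle $TN$ is stably the sum of the $\gamma^D$ over the invariant divisors $D$ of $N$. Two of these have class $x$ and degree $1$ on $A$. Two have classes $y-x+u$ and $y-x+v$, and degree $-1$. All the others have degree $0$. If $D$ has degree $d$, write $\ev^*D=dh+p^*\beta$. Then
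\[
p_!\ev^*\gamma^D=
\begin{cases}
E^*\otimes\gamma^\beta&(d=1),\\
\gamma^\beta&(d=0),\\
0&(d=-1).
\end{cases}
\]
The first Chern classes are $2\beta$, $\beta$ and $0$. Hence, modulo $2$,
\[
w_2(\cC)\equiv\sum_{D(A)=0}\ev^*D=\ev^*\big(c_1(N)-2y-u-v\big)\equiv\ev^*\big(w_2(N)+u+v\big).\qedhere
\]
\end{proof}

\begin{Cor}\label{cor:effective}
If $\varphi$ is a symplectomorphism from $N$ to a K\"ahler manifold, then $\varphi_*A$ is represented by a holomorphic sphere.
\end{Cor}
\begin{proof}
Otherwise Lemma \ref{lem:moduli} applies to the pull-back $J_1$ of the complex structure, with $\cC(J_1)$ empty. Then the complex submanifold $Z\times T$ of the K\"ahler manifold $N$ is null-homologous, which is impossible.
\end{proof}

\begin{Theo}\label{theo:obstruction}
There is no symplectomorphism $\varphi:M\times T\to M'\times T'$ with $\varphi_*A=A$.
\end{Theo}
\begin{proof}
Suppose that $\varphi$ is one, and apply Lemma \ref{lem:moduli} to the pull-back $J_1$ of the complex structure of $N'$. The map $\ev$ identifies the two boundary components of $\cC$ with
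\[
Z_0=Z\times T\quad\text{and}\quad Z_1=\varphi^{-1}(Z'\times T'),
\]
which are connected and simply connected. Since $\cC$ is orientable, $[Z_0]=\pm[Z_1]$, that is,
\begin{equation}\label{eq:phiq}
\varphi^*q=\pm q .
\end{equation}

We first show that $\varphi^*$ preserves $x$, $y$ and $u+v$. Put $R=\HH^*(X\times T)$, write $V=\bigoplus\gamma^{\alpha_i}$, and put $F=\prod(y+\alpha_i)$. By \eqref{eq:ring}, the relation $Fq=0$ holds on $N$ and on $N'$, and $\HH^*(N)$ is free over $R$ with basis $1,y,\dots,y^{j+1}$. Note that $j+1\geq2$.

If two nonzero classes $ay+\xi$ and $a'y+\xi'$ in $\HH^2(N)$, with $\xi,\xi'\in R$, have zero product, then $aa'=0$ and $a\xi'+a'\xi=0$. This forces $a=a'=0$. Since $x^2=t_i^2=e_1e_2=0$, we conclude that $\varphi^*$ maps $\HH^2(X)$ into $R$. As $\varphi^*x$ takes the value $1$ on $A$, we have $\varphi^*x=x+\xi$ with $\xi\in\HH^2(B\times T)$. Its square $2x\xi+\xi^2$ vanishes, so $\xi=0$ by the K\"unneth formula.

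Next write $\varphi^*y=ay+b$ with $a\in\Z$ and $b\in R$. By \eqref{eq:q}, the coefficient of $y^2$ in \eqref{eq:phiq} shows that $a=\pm1$ and $\varphi^*q=q$. Therefore
\[
(\varphi^*F-a^jF)\,q=0 .
\]
The first factor is a polynomial in $y$ over $R$ of degree at most $j-1$. Because $c_1(V)=0$, its coefficient of $y^{j-1}$ is $a^{j-1}jb$. This is also the coefficient of $y^{j+1}$ in the product, so $b=0$. The coefficient of $y$ in $\varphi^*q=q$ now gives
\[
a\,\varphi^*(u+v-2x)=u+v-2x .
\]
Evaluating on $A$, we get $a=1$. Hence $\varphi^*y=y$ and $\varphi^*(u+v)=u+v$.

Consequently $Z_0$ and $Z_1$ are the zero sets of transverse sections of the bundles
\[
\nu_0=W\otimes\gamma^{y-x}\quad\text{and}\quad
\nu_1=\varphi^*(W'\otimes\gamma^{y-x})\cong W'\otimes\gamma^{y-x}
\]
over $N$. They have the same first Chern class, which is congruent to $u+v$ modulo $2$. By Lemma \ref{lem:moduli}, the hypotheses of Lemma \ref{lem:bordism} are satisfied.

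Fix a point of $\CP^1$ and a point of $T$, and let $g:B\to N$ be the section given by the summand $\uC$ of $V$. Then $g^*x=g^*y=0$, so that $g^*\nu_0\cong W$ and $g^*\nu_1\cong W'$. Lemma \ref{lem:bordism} gives $\Arf(W)=\Arf(W')$, which contradicts Proposition \ref{prop:pair}.
\end{proof}

\section{Proofs of Theorems \ref{main1}, \ref{main2} and \ref{main3}}\label{sec6}

A symplectomorphism preserves the area and the first Chern number of a homology class. Also, in a product of K\"ahler manifolds with integral forms, a holomorphic sphere of area one is constant in all factors but one.

\begin{proof}[Proof of Theorem \ref{main1}]
Take $V=\uC$ and the forms $\omega_1$, $\omega'_1$. Let $T=\CP^{n-6}$, with lines of area one. Then $M\times T$ and $M'\times T$ are symplectic toric manifolds of complex dimension $n$. They are weakly symplectomorphic by Proposition \ref{prop:small}. Suppose that $\varphi:M\times T\to M'\times T$ is a symplectomorphism. By Corollary \ref{cor:effective}, the class $\varphi_*A$ is represented by a holomorphic sphere of area one with $c_1=0$. Since $c_1$ is positive on the curves of $T$, this sphere is constant in $T$. So $\varphi_*A=A$ by Lemma \ref{lem:lines}, contrary to Theorem \ref{theo:obstruction}.
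\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Take $V$ as in Proposition \ref{prop:large}. It satisfies \eqref{eq:V}, and (1) and (2) hold. A symplectomorphism for $\lambda=1/r$ is also one for the forms $r\omega_{1/r}$ and $r\omega'_{1/r}$. It sends $A$ to $A$ by Corollary \ref{cor:effective} and Lemma \ref{lem:lines}. This is excluded by Theorem \ref{theo:obstruction}, with $T$ and $T'$ points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Take $V=\uC$ and the forms $\omega_1$, $\omega'_1$, and put
\[
N_a=M^a\times(M')^{k-a}\qquad(0\leq a\leq k).
\]
These manifolds are weakly symplectomorphic by Proposition \ref{prop:small}. Suppose that $\varphi:N_a\to N_b$ is a symplectomorphism with $a>b$. By Corollary \ref{cor:effective} and Lemma \ref{lem:lines}, $\varphi_*$ sends the class $A$ of each factor $M$ of $N_a$ to the class $A$ of some factor of $N_b$. Since $\varphi_*$ is injective and $a>b$, one of these classes is sent to the class $A$ of a factor $M'$. After the factors are reordered, this contradicts Theorem \ref{theo:obstruction}.
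\end{proof}

\end{document}
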